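\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Fp{\mathbb{F}_p}
\def\bA{\mathbb{A}}
\def\bP{\mathbb{P}}
\def\Gm{\mathbb{G}_m}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cB{\mathcal{B}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\Hom{\mathrm{Hom}}
\def\Gal{\mathrm{Gal}}
\def\Sel{\mathrm{Sel}}
\def\Fr{\mathrm{Fr}}
\def\Hu{H^1_{\mathrm{ur}}}
\def\bmu{\boldsymbol{\mu}}
\def\too{\longrightarrow}

\title{Multiple $\Z_p$-extensions are not large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A field is {\em large} if no smooth curve over it has a finite, nonempty set of
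rational points. One usually shows that an infinite algebraic extension of $\Q$ is
not large by finding an abelian variety of finite rank over it. For a general
$\Z_p^d$-extension of a number field no such abelian variety is known. We prove
that nevertheless none of these fields is large. Over each of them there is a
smooth projective curve with a single rational point.
\end{abstract}

\maketitle

\section{Introduction}

\begin{defn}[Pop \cite{pop}]
A field $K$ is {\em large} (or {\em ample}) if there is no smooth curve $C$ over
$K$ for which $C(K)$ is finite and nonempty.
\end{defn}

Number fields are not large, and $\bar\Q$ is. For most of the naturally occurring
fields in between, such as the maximal abelian extension $F^{\mathrm{ab}}$ of a
number field $F$, the answer is unknown; see the survey \cite{BSF}. Largeness
passes to algebraic extensions \cite[Proposition 1.2]{pop}, so one large subfield
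would decide the matter for $F^{\mathrm{ab}}$. The first candidates are the
fields of Iwasawa theory.

\begin{defn}
Let $p$ be a prime and $d \ge 0$. A {\em $\Z_p^d$-extension} of a number field $F$
is a Galois extension $K/F$ with $\Gal(K/F) \cong \Z_p^d$.
\end{defn}

Can such a field be large? We have not seen the question in print in this
generality, and the answers we know of cover special fields only. They rest on a
theorem of Fehm and Petersen \cite{FP}, by which a nonzero abelian variety over a
large subfield of $\bar\Q$ has infinite rank. Elliptic curves of finite rank are
supplied by Kato and Rohrlich \cite{kato,rohrlich} for the cyclotomic
$\Z_p$-extension of an abelian field, and by Bertolini and Darmon \cite{BD} for
many anticyclotomic $\Z_p$-extensions of imaginary quadratic fields. Mazur's
control theorem \cite{mazur} applies to any $\Z_p$-extension of $F$, once one has
an abelian variety over $F$, ordinary at $p$, with finite $p^\infty$-Selmer group.

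When $d \ge 2$ this last hypothesis no longer bounds the rank. In general it gives
only the estimate $O(p^{(d-1)n})$ in the $n$-th layer (see \cite{greenberg,HL}).
Growth of that order does occur in $\Z_p^2$-extensions, as Heegner points show
\cite{cornut,vatsal}. We answer the question for all $F$, $p$ and $d$.

\begin{thm}
\label{main}
No $\Z_p^d$-extension $K$ of a number field $F$ is large. In fact there is a
smooth, projective, geometrically connected curve $C$ over $F$ with $|C(K)| = 1$.
\end{thm}

\begin{cor}
\label{maincor}
Let $F$ be a number field and $p$ a prime. None of the following fields is large,
and none of them has a large finite extension:
\begin{enumerate}
\item[(i)] the compositum of all $\Z_p$-extensions of $F$,
\item[(ii)] the maximal abelian extension of $F$ unramified outside $p\infty$,
\item[(iii)] the field $F(B[p^\infty])$, where $B$ is an abelian variety over $F$
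with complex multiplication over $\bar F$.
\end{enumerate}
\end{cor}

The proof allows the rank to be infinite. After enlarging the base field, we
twist a CM elliptic curve to get an abelian variety whose group of points in the
tower is killed by a nonzero element of the {\em integral group ring} of the
Galois group (Theorem \ref{relthm}). Such an element is one linear relation, of
fixed length, among the conjugates of every point. In Section \ref{rel} we show
that on a suitable curve the relation forces all points into finitely many
subextensions of smaller dimension. These are then treated by induction, with a
new abelian variety for each.

The twist is found by the method of Mazur and Rubin \cite{ds,big}, who shrink a
Selmer group by ramifying at primes chosen with the Chebotarev theorem. The
passage from the Iwasawa algebra to the group ring is a theorem of Monsky
\cite{monsky}. Group ring relations were used to bound torsion points on curves
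by Hrushovski \cite{hrushovski}, and the argument with poles in Lemma \ref{orbit}
is in the spirit of Sinnott \cite{sinnott}.

All fields below lie in a fixed $\bar\Q$, apart from completions, and $G_N$ is the
absolute Galois group of a field $N$.

\section{Relations}
\label{rel}

Throughout this section $K$ is a $\Z_p^d$-extension of a number field $F$. For an
intermediate field $M$ of $K/F$, write $r(M)$ for the $\Z_p$-rank of $\Gal(M/F)$.

\begin{defn}
\label{reldef}
An intermediate field $M$ {\em has a relation} if there are a finite extension
$L/F$ and a nonzero abelian variety $A$ over $L$ such that
\begin{enumerate}
\item[(i)] $\Gamma := \Gal(ML/L)$ is torsion-free,
\item[(ii)] $\theta A(ML) = 0$ for some nonzero $\theta \in \Z[\Gamma]$.
\end{enumerate}
Here $\Z[\Gamma]$ is the ordinary group ring, whose elements are finite sums.
\end{defn}

\begin{defn}
A subset $U \subset K$ is a {\em neighborhood} if there is an \'etale morphism of
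finite type $t : C \to \bA^1$ over $F$ with $0 \in t(C(F))$ and
$t(C(K)) \subset U$.
\end{defn}

These sets are neighborhoods of $0$ in the \'etale-open topology of \cite{JTWY}.
Taking fiber products over $\bA^1$ shows that a finite intersection of
neighborhoods is a neighborhood. If $U$ is a neighborhood and $a \in F^\times$,
then so is $aU$.

Until the end of the proof of Proposition \ref{descend}, fix a field $M$ that has
a relation, and fix $L, A, \Gamma, \theta$ as in Definition \ref{reldef}. We view
$\Gamma$ as a subgroup of $\Gal(M/F)$, and write
$$
\theta = c_1\gamma_1 + \cdots + c_s\gamma_s
$$
with nonzero integers $c_j$ and distinct $\gamma_j \in \Gamma$.

\begin{lem}
\label{curve}
There are a smooth, projective, geometrically connected curve $D$ over $F$, a
point $R_0 \in D(F)$, a morphism $\varphi : D_L \to A$, an invariant differential
$\omega$ on $A$, and a finite morphism $f : D \to \bP^1$ over $F$ such that:
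\begin{enumerate}
\item[(i)] the degree $n$ of $f$ is greater than $1$ and is not a power of $p$,
\item[(ii)] $f(R_0) = 0$, and $f$ is unramified at $R_0$ and above $\infty$,
\item[(iii)] every geometric fiber of $f$ has at least $n-1$ points,
\item[(iv)] $\varphi^*\omega$ does not vanish at any ramification point of $f$.
\end{enumerate}
\end{lem}

\begin{proof}
By Bertini's theorem, the restriction of scalars of $A$ from $L$ to $F$ contains a
smooth, projective, geometrically connected curve $D$ through the origin $R_0$.
The inclusion corresponds to a nonconstant morphism $\varphi : D_L \to A$. Since
the characteristic is zero, $\varphi^*\omega \ne 0$ for some $\omega$.

Take a large $n$ that is not a power of $p$, and embed $D$ in projective space by
the linear system $|nR_0|$. A general pencil of hyperplanes is a Lefschetz pencil.
It therefore defines a morphism of degree $n$ that satisfies (iii). It is also a
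nonempty open condition on the pencil that this morphism be unramified at $R_0$
and at the zeros of $\varphi^*\omega$. The $F$-points of a Grassmannian are
Zariski dense, so some pencil over $F$ has all these properties. Choosing the
coordinate on $\bP^1$ suitably gives (ii).
\end{proof}

Fix these data, and let $\cB \subset \bar\Q^\times$ be the finite set of nonzero
branch values of $f$. Let $\pi : \tilde D \to \bP^1$ be the Galois closure of $f$
over $\bar\Q$, and let $\rho_1,\ldots,\rho_n : \tilde D \to D$ be the morphisms
with $f \circ \rho_i = \pi$. For every point $x$ of $\tilde D$, the points
$\rho_1(x),\ldots,\rho_n(x)$ list the fiber of $f$ above $\pi(x)$, with
multiplicities. For $I \subset \{1,\ldots,n\}$ define a morphism
$\varphi_I : \tilde D \to A$ and a rational function $h_I$ on $\tilde D$ by
$$
\varphi_I := \sum_{i \in I} \varphi \circ \rho_i, \qquad
\varphi_I^*\omega = h_I \, \frac{d\pi}{\pi}.
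$$
Call $I$ {\em proper} if $0 < |I| < n$.

\begin{lem}
\label{poles}
Suppose $I$ is proper. Then $h_I$ has a pole above some point of $\cB$, and it has
no pole above $\Gm - \cB$.
\end{lem}

\begin{proof}
Write $\varphi^*\omega = h \, df/f$. By Lemma \ref{curve}(iv), the poles of $h$
above $\Gm$ are exactly the ramification points of $f$ above $\Gm$. Since $\omega$
is invariant, $h_I = \sum_{i \in I} h \circ \rho_i$. This gives the second
assertion.

The Galois group of $\pi$ permutes the $\rho_i$ transitively. It is generated by
the inertia groups at the points above $\cB$, because $\pi$ is unramified above
$\infty$ and $\bP^1 - \{0\}$ is simply connected. So there is a point $x$ above
$\cB$ whose inertia group does not preserve $I$. By Lemma \ref{curve}(iii) this
group is generated by a transposition $(i\;i')$, where $\rho_i(x) = \rho_{i'}(x)$
is the only ramification point in its fiber. Exactly one of $i, i'$ lies in $I$,
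so exactly one term of $h_I$ has a pole at $x$.
\end{proof}

\begin{defn}
Let $Z \subset \Gm^s(\bar\Q)$ be the set of $(t_1,\ldots,t_s)$ for which there are
proper sets $I_1,\ldots,I_s$ and points $x_1,\ldots,x_s \in \tilde D(\bar\Q)$ with
\begin{equation}
\label{zdef}
\pi(x_j) = t_j \ \text{ for every $j$}, \qquad
\sum_{j=1}^s c_j \varphi_{I_j}(x_j) = 0.
\end{equation}
Let $U_0 := f(D(K)) - \{\infty\}$.
\end{defn}

The set $Z$ is Zariski closed, since $\pi$ is finite and there are finitely many
choices of the $I_j$. The set $U_0$ is a neighborhood by Lemma \ref{curve}(ii).

\begin{lem}
\label{inZ}
If $u \in U_0 \cap M$ is nonzero, then $(\gamma_1 u,\ldots,\gamma_s u) \in Z$.
\end{lem}

\begin{proof}
Choose $R \in D(K)$ with $f(R) = u$, and let $\Omega \subset f^{-1}(u)$ be its
$G_M$-orbit. The group $\Gal(K/M)$ is pro-$p$, so $|\Omega|$ is a power of $p$.
By Lemma \ref{curve}(i) it follows that $0 < |\Omega| < n$. The point
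$$
P := \sum_{R' \in \Omega} \varphi(R')
$$
lies in $A(ML)$. Lift each $\gamma_j$ to $\tilde\gamma_j \in G_L$. Then
$\gamma_j P$ is the sum of the values of $\varphi$ on $\tilde\gamma_j\Omega$,
which is a subset of $f^{-1}(\gamma_j u)$ with $|\Omega|$ elements. Hence
$\gamma_j P = \varphi_{I_j}(x_j)$ for a point $x_j$ above $\gamma_j u$ and a proper
set $I_j$. Now $\theta P = 0$ gives \eqref{zdef}.
\end{proof}

\begin{lem}
\label{orbit}
Suppose $t_1,\ldots,t_s \in \bar\Q^\times$ and $(at_1,\ldots,at_s) \in Z$ for
infinitely many $a$. Then there are an index $j \ne 1$ and $b, b' \in \cB$ with
$t_j/t_1 = b'/b$.
\end{lem}

\begin{proof}
One choice of $I_1,\ldots,I_s$ serves for infinitely many $a$. For this choice
consider the closed subset
$$
\Bigl\{(a,x_1,\ldots,x_s) : \pi(x_j) = at_j \text{ for every $j$}, \
\sum_j c_j\varphi_{I_j}(x_j) = 0 \Bigr\} \subset \Gm \times \tilde D^s.
$$
It is finite over $\Gm$ and has infinite image, so one of its components is a
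curve on which $a$ is nonconstant. Let $X$ be the smooth projective model of that
component. The morphisms $x_j : X \to \tilde D$ are nonconstant, hence surjective.
Each of them pulls $d\pi/\pi$ back to $da/a \ne 0$. Pulling $\omega$ back by the
zero morphism $\sum_j c_j \varphi_{I_j} \circ x_j$, we get
\begin{equation}
\label{sum}
\sum_{j=1}^s c_j \, h_{I_j} \circ x_j = 0.
\end{equation}

By Lemma \ref{poles} there is a point $y \in X(\bar\Q)$ such that $x_1(y)$ is a
pole of $h_{I_1}$ lying above some $b \in \cB$. Then $a(y) = b/t_1$. By
\eqref{sum}, there is a $j \ne 1$ such that $x_j(y)$ is a pole of $h_{I_j}$. This
pole lies above $bt_j/t_1 \in \Gm$, so $bt_j/t_1 \in \cB$ by Lemma \ref{poles}
again.
\end{proof}

\begin{prop}
\label{descend}
Suppose $M$ has a relation. Then there are a neighborhood $U$ and intermediate
fields $M_1,\ldots,M_m$ of $M/F$, where $m \ge 0$, such that $r(M_i) < r(M)$ for
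every $i$ and
$$
U \cap M \subset \{0\} \cup M_1 \cup \cdots \cup M_m.
$$
\end{prop}

\begin{proof}
Let $F^\times$ act diagonally on $\Gm^s$. Since the Zariski topology is
noetherian, there is a finite nonempty set $T \subset F^\times$ with
\begin{equation}
\label{noeth}
\bigcap_{a \in T} a^{-1}Z = \bigcap_{a \in F^\times} a^{-1}Z.
\end{equation}
Put $U := \bigcap_{a \in T} a^{-1}U_0$, and suppose $t \in U \cap M$ is nonzero.
Lemma \ref{inZ} shows that $(a\gamma_1 t,\ldots,a\gamma_s t) \in Z$ for every
$a \in T$. By \eqref{noeth} the same holds for every $a \in F^\times$. Therefore,
by Lemma \ref{orbit}, $t$ satisfies one of the finitely many equations
\begin{equation}
\label{eigen}
b\,\gamma_j t = b'\gamma_1 t \qquad (j \ne 1, \ b, b' \in \cB).
\end{equation}

Let $M_1,\ldots,M_m$ be the fields generated over $F$ by the solutions in $M$ of
the individual equations \eqref{eigen}. The quotient of two nonzero solutions of
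the same equation is fixed by $\delta := \gamma_1^{-1}\gamma_j$. So the
corresponding field $M_i$ lies in a finite extension of the fixed field of
$\delta$ in $M$. As $\Gamma$ is torsion-free, $\delta$ has infinite order in
$\Gal(M/F)$, and therefore $r(M_i) < r(M)$.
\end{proof}

\begin{cor}
\label{zero}
If every intermediate field of $K/F$ has a relation, then $\{0\}$ is a
neighborhood.
\end{cor}

\begin{proof}
We claim that every intermediate field $M$ meets some neighborhood only in $0$,
and argue by induction on $r(M)$. Take $U$ and $M_1,\ldots,M_m$ from Proposition
\ref{descend}; if $r(M) = 0$ then $m = 0$. By induction there are neighborhoods
$U_i$ with $U_i \cap M_i = \{0\}$ for $1 \le i \le m$. Then
$U \cap U_1 \cap \cdots \cap U_m$ meets $M$ only in $0$. The corollary is the case
$M = K$ of the claim.
\end{proof}

\section{Selmer groups}
\label{sel}

Choose an imaginary quadratic field $k$ in which $p$ splits, say
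$p\cO_k = \p\bar\p$, and an elliptic curve $E$ with complex multiplication by
$\cO_k$. In this section $L$ is a number field such that
\begin{equation}
\label{hyp}
\begin{gathered}
\text{$k \subset L$, the curve $E$ is defined over $L$,}\\
\text{$E$ has good reduction at every prime of $L$, and $E[p^2] \subset E(L)$.}
\end{gathered}
\end{equation}
Such fields exist, because $E$ has potentially good reduction everywhere
\cite{ST}, and \eqref{hyp} is inherited by finite extensions. We normalize the
action of $\cO_k$ so that it acts on the tangent space through $k \subset L$. Then
$E[\p^\infty] \cong \Q_p/\Z_p$ is unramified at all primes not dividing $\p$.

By \eqref{hyp}, $L$ is totally imaginary and contains $\bmu_{p^2}$. Fix an
isomorphism $\bmu_p \cong \Fp$. For each prime $v$ of $L$, the cup product is then
a perfect pairing $\langle\;,\;\rangle_v$ on
$H^1(L_v,\Fp) = \Hom(G_{L_v},\Fp)$. It is alternating; when $p = 2$ this is
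because $-1$ is a square. The space $H^1(L_v,\Fp)$ has dimension $2$ if
$v \nmid p$, and dimension $[L_v:\Q_p]+2$ if $v \mid p$. The unramified
homomorphisms form a line $\Hu(L_v,\Fp)$. We write $c_v$ for the localization at
$v$ of a global class $c$.

\begin{defn}
A homomorphism $\chi \in H^1(L,\Fp)$ is {\em admissible} if
\begin{itemize}
\item $\chi_v$ is unramified and nonzero for every $v \mid p$,
\item $\chi$ is ramified at two primes of different residue characteristics.
\end{itemize}
For such a $\chi$ and each prime $v$, put
$$
\cH_v(\chi) := \begin{cases}
\Hu(L_v,\Fp)^\perp & \text{if $v \mid \p$,}\\
\Fp\,\chi_v & \text{if $\chi$ is ramified at $v$,}\\
\Hu(L_v,\Fp) & \text{otherwise,}
\end{cases}
$$
and define
\begin{align*}
\Sel(\chi) &:= \{c \in H^1(L,\Fp) : \text{$c_v \in \cH_v(\chi)$ for all $v$}\},\\
\Sel^*(\chi) &:= \{c \in H^1(L,\Fp) :
   \text{$c_v \in \cH_v(\chi)^\perp$ for all $v$}\}.
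\end{align*}
Let $\Sigma(\chi)$ consist of the places dividing $p\infty$ and the primes where
$\chi$ ramifies.
\end{defn}

Admissible homomorphisms exist by Kummer theory and weak approximation. Since the
local pairings are alternating, $\chi$ belongs to both $\Sel(\chi)$ and
$\Sel^*(\chi)$.

\begin{lem}
\label{equal}
If $\chi$ is admissible, then $\dim\Sel(\chi) = \dim\Sel^*(\chi)$.
\end{lem}

\begin{proof}
Since $\bmu_p \cong \Fp$, the formula of Greenberg and Wiles
\cite[Theorem 8.7.9]{NSW} reads
$$
\dim\Sel(\chi) - \dim\Sel^*(\chi) = \sum_v \bigl(\dim\cH_v(\chi) - 1\bigr),
$$
where the sum includes the complex places, with $\cH_v(\chi) = 0$. The complex
places contribute $-[L:k]$. The primes above $\p$ contribute
$\sum_{v \mid \p}[L_v:\Q_p] = [L:k]$. All other terms are zero.
\end{proof}

The next proposition adapts the method of \cite[\S9]{ds} and \cite[\S3]{big} to a
module with trivial Galois action. Here three new primes are used at each step.

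\begin{prop}
\label{twist}
There is an admissible $\chi$ with $\Sel(\chi) = \Fp\,\chi$.
\end{prop}

\begin{proof}
Suppose $\chi$ is admissible and $\dim\Sel(\chi) \ge 2$. It is enough to find an
admissible $\chi'$ with $\dim\Sel(\chi') = \dim\Sel(\chi) - 1$.

Put $\Sigma := \Sigma(\chi)$. Let $V \subset H^1(L,\Fp)$ be the finite group of
classes unramified outside $\Sigma$, and let $L_V/L$ be the abelian extension with
$V = \Hom(\Gal(L_V/L),\Fp)$. By Lemma \ref{equal} we can choose $z \in \Sel(\chi)$
and $z^* \in \Sel^*(\chi)$, neither of them in $\Fp\,\chi$. A group is not the
union of two proper subgroups, so there are $\sigma_1, \sigma_2 \in \Gal(L_V/L)$
with
\begin{equation}
\label{sigma}
\chi(\sigma_1) = 1, \qquad \chi(\sigma_2) = 0, \qquad z(\sigma_2) \ne 0, \qquad
z^*(\sigma_2) \ne 0.
\end{equation}
Put $\sigma_3 := (\sigma_1\sigma_2)^{-1}$. Use the Chebotarev theorem to choose
distinct primes $\q_1,\q_2,\q_3 \notin \Sigma$ with Frobenius elements
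$\sigma_1,\sigma_2,\sigma_3$, and let $Q$ be the set of these primes.

For $c \in H^1(L,\Fp)$ let $\partial_i(c) := \langle c_{\q_i}, u_i\rangle_{\q_i}$,
where $u_i \in \Hu(L_{\q_i},\Fp)$ sends Frobenius to $1$. Thus $\partial_i(c) = 0$
if and only if $c$ is unramified at $\q_i$, and
$$
\langle c_{\q_i}, x_{\q_i}\rangle_{\q_i} = \partial_i(c)\,x(\sigma_i)
\qquad\text{for every $x \in V$.}
$$
Consider the classes that are locally zero on $\Sigma$ and unramified outside $Q$.
By Poitou--Tate duality \cite[Theorem 2.3.4]{kolysys}, their image in $\Fp^3$
under $(\partial_1,\partial_2,\partial_3)$ is the orthogonal complement of
$$
\{(x(\sigma_1),x(\sigma_2),x(\sigma_3)) : x \in V\}.
$$
This complement contains $(1,1,1)$. Let $\chi_0$ be such a class with image
$(1,1,1)$, and put $\chi' := \chi + \chi_0$. Then $\chi'$ is admissible,
$\partial_i(\chi') = 1$ for every $i$, and $\cH_v(\chi') = \cH_v(\chi)$ for every
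$v \notin Q$.

Suppose $c \in \Sel(\chi')$ and $x \in \Sel^*(\chi)$. The local pairings of $c$
and $x$ vanish outside $Q$, so the reciprocity law gives
$$
0 = \sum_{i=1}^3 \partial_i(c)\,x(\sigma_i)
  = \bigl(\partial_1(c) - \partial_3(c)\bigr)x(\sigma_1)
  + \bigl(\partial_2(c) - \partial_3(c)\bigr)x(\sigma_2).
$$
Taking $x = \chi$ and then $x = z^*$, and using \eqref{sigma}, we find that the
three numbers $\partial_i(c)$ are equal. Hence $c - \partial_1(c)\chi'$ is
unramified at each $\q_i$. Its localization there is also a multiple of the
ramified class $\chi'_{\q_i}$, so it is zero. Conversely, a class in $\Sel(\chi)$
that vanishes on $\sigma_1$ and $\sigma_2$ is locally zero on $Q$, and so lies in
$\Sel(\chi')$. Therefore
$$
\Sel(\chi') = \Fp\,\chi' \oplus
   \{c \in \Sel(\chi) : c(\sigma_1) = c(\sigma_2) = 0\}.
$$
By the conditions on $\chi$ and $z$ in \eqref{sigma}, the second summand has
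codimension $2$ in $\Sel(\chi)$.
\end{proof}

For the rest of this section fix $\chi$ as in Proposition \ref{twist}, and let
$L_\Sigma$ be the maximal extension of $L$ unramified outside $\Sigma(\chi)$. Let
$\zeta$ be a primitive $p$-th root of unity and $\lambda := 1 - \zeta$.

\begin{defn}
\label{Adef}
Let $A$ be the twist of $E \otimes \Z[\zeta] \cong E^{p-1}$ by $\chi$, as in
\cite{MRS}. This is an abelian variety over $L$ with an action of $\cO_k$, and
$$
A(\bar\Q) = E(\bar\Q) \otimes_\Z \Z[\zeta], \qquad
\sigma(P \otimes \alpha) = \sigma P \otimes \zeta^{\chi(\sigma)}\alpha
\quad\text{for $\sigma \in G_L$.}
$$
Put $W := A[\p^\infty]$. For a field $N$ between $L$ and $L_\Sigma$, let $S(N)$ be
the group of classes in $H^1(L_\Sigma/N,W)$ that vanish on the inertia group of
every prime of $N$ not dividing $\p$.
\end{defn}

As a $\Z_p[\zeta]$-module, $W$ is isomorphic to $\Q_p(\zeta)/\Z_p[\zeta]$. Since
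$E[p^2] \subset E(L)$,
\begin{equation}
\label{action}
\text{$\sigma \in G_L$ acts on $W[\lambda^2]$ as multiplication by
$1 - \chi(\sigma)\lambda$.}
\end{equation}
In particular we may identify $W[\lambda]$ with the trivial module $\Fp$.

\begin{lem}
\label{base}
The group $S(L)$ is finite.
\end{lem}

\begin{proof}
The $\lambda$-torsion in $H^1(L_\Sigma/L,W)$ is a quotient of the finite group
$H^1(L_\Sigma/L,\Fp)$. So it suffices to show that if $c \in S(L)$ and
$\lambda^2 c = 0$, then $\lambda c = 0$.

Lift such a $c$ to $H^1(L,W[\lambda^2])$. Let $x \in H^1(L,\Fp)$ be the image of
the lift under the map induced by the surjection in
\begin{equation}
\label{ses}
0 \too W[\lambda] \too W[\lambda^2] \xrightarrow{\ \lambda\ } W[\lambda] \too 0.
\end{equation}
Then $x$ maps to $\lambda c$ in $H^1(L,W)$. By \eqref{action}, the connecting maps
of \eqref{ses} are cup product with $\chi$, up to sign. We will check that
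$x \in \Sel(\chi)$.

Since $x$ comes from $H^1(L,W[\lambda^2])$, we have $x \cup \chi = 0$. If
$v \mid \p$ then $\chi_v$ spans $\Hu(L_v,\Fp)$, so $x_v \in \cH_v(\chi)$.

Now let $v \nmid \p$, with inertia group $I_v$ and Frobenius $\Fr_v$. The class
$c_v$ lies in the unramified subgroup of $H^1(L_v,W)$, which is isomorphic to
$W^{I_v}/(\Fr_v - 1)W^{I_v}$. If $\chi$ is ramified at $v$, then
$W^{I_v} = W[\lambda]$. If not, then $W^{I_v} = W$, and $\Fr_v - 1$ is surjective
on $W$ because $A(L_v)$ has finite torsion. In both cases $\lambda c_v = 0$. Hence
$x_v$ has the form $\sigma \mapsto \sigma w - w$ for some $w \in W$ such that
$\lambda w$ is fixed by $G_{L_v}$. If $\chi$ is unramified at $v$, this shows that
$x_v$ is unramified. If $\chi$ is ramified at $v$, then $w \in W[\lambda^2]$, and
$x_v \in \Fp\,\chi_v$ by \eqref{action}.

Thus $x \in \Sel(\chi) = \Fp\,\chi$. By \eqref{action} the multiples of $\chi$
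become coboundaries in $W$, so $\lambda c = 0$.
\end{proof}

A $\Z_p^e$-extension of $L$ is unramified outside $p$, so it lies in $L_\Sigma$.

\begin{lem}
\label{tors}
If $N$ is a $\Z_p^e$-extension of $L$, then $p$ kills the torsion subgroup of
$A(N)$.
\end{lem}

\begin{proof}
Let $\ell$ be any prime. Since $\chi$ is admissible, it is ramified at some prime
$v \nmid p\ell$. The inertia group at $v$ lies in $G_N$, and it acts on
$A[\ell^\infty]$ through $\zeta^\chi$ because $E$ has good reduction. So
$A(N)[\ell^\infty]$ is killed by $\lambda$, which divides $p$.
\end{proof}

The following is a control theorem of the usual kind \cite{mazur,greenberg}.

\begin{prop}
\label{control}
Suppose $N$ is a $\Z_p^e$-extension of $L$, with Galois group $\Gamma$. Then
$S(N)$ is killed by a nonzero element of $\Z_p[[\Gamma]]$.
\end{prop}

\begin{proof}
We first show that $S(N)^\Gamma$ is finite. In the exact sequence
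$$
H^1(L_\Sigma/L,W) \too H^1(L_\Sigma/N,W)^\Gamma \too H^2(\Gamma,W^{G_N})
$$
the last term is finite by Lemma \ref{tors}. So we need only show that the inverse
image $S'$ of $S(N)^\Gamma$ in $H^1(L_\Sigma/L,W)$ is finite.

Let $c \in S'$. If $v \nmid p$ then $I_v \subset G_N$, so $c$ vanishes on $I_v$.
If $v \mid \bar\p$ then $I_v$ acts trivially on $W$, and $c$ restricts to a
$G_{L_v}$-equivariant homomorphism $I_v \to W$. This homomorphism vanishes on
$I_v \cap G_N$, so it factors through the image $\Gamma_v$ of $I_v$ in $\Gamma$.
Conjugation acts trivially on $\Gamma_v$, because $\Gamma$ is abelian. Therefore
the homomorphism takes values in the finite group $W^{G_{L_v}}$. We obtain an
exact sequence
$$
0 \too S(L) \too S' \too \bigoplus_{v \mid \bar\p} \Hom(\Gamma_v, W^{G_{L_v}}),
$$
and $S'$ is finite by Lemma \ref{base}.

Let $X$ be the Pontryagin dual of $S(N)$, on which $\xi \in \Z_p[[\Gamma]]$ acts by
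$(\xi x)(c) = x(\xi c)$, and let $J$ be the augmentation ideal. We have shown that
$X/JX$ is finite. By Nakayama's lemma $X$ is finitely generated, and its
localization at the prime ideal $J$ is zero. So some element outside $J$ kills
$X$, and hence kills $S(N)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{thm}[Monsky, Theorem 2.6 of \cite{monsky}]
\label{monsky}
Suppose $\Gamma \cong \Z_p^e$ and $\xi \in \Z_p[[\Gamma]]$ is nonzero. Then there
is a finite set $\Delta \subset \Gamma - \{1\}$ such that every character
$\psi : \Gamma \to \bar\Q_p^\times$ of finite order with $\psi(\xi) = 0$ is trivial
on some element of $\Delta$.
\end{thm}

Monsky shows that these characters form a finite union of sets, each defined by
equations $\psi(\tau) = \epsilon$ with $\tau \in \Gamma - \Gamma^p$ and $\epsilon$
a root of unity. Since $\xi \ne 0$, each set has at least one equation. To get the
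statement above, pick one equation for each set and raise $\tau$ to the order of
$\epsilon$.

\begin{thm}
\label{relthm}
Suppose $L$ satisfies \eqref{hyp}, and $A$ is the abelian variety of Definition
\ref{Adef}. Then for every $\Z_p^e$-extension $N/L$, the group $A(N)$ is killed by
a nonzero element of $\Z[\Gal(N/L)]$.
\end{thm}

\begin{proof}
Put $\Gamma := \Gal(N/L)$. Let $\xi \ne 0$ kill $S(N)$, as in Proposition
\ref{control}. Let $\Delta$ be the set given by Theorem \ref{monsky}, and put
$$
\theta_0 := \prod_{\delta \in \Delta}(\delta - 1) \in \Z[\Gamma].
$$
The group ring of a torsion-free abelian group is a domain, so $\theta_0 \ne 0$.

Let $N'$ be a finite extension of $L$ in $N$. The $\p$-part of the Kummer map is a
$\Gamma$-equivariant injection
\begin{equation}
\label{kummer}
A(N') \otimes_{\cO_k} k_\p/\cO_{k,\p} \too H^1(L_\Sigma/N',W).
\end{equation}
Suppose $w \nmid \p$ is a prime of $N'$. The logarithm identifies a subgroup of
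finite index in $A(N'_w)$ with a lattice in the tangent space, and a generator of
a power of $\p$ acts invertibly on that lattice. Hence
$A(N'_w) \otimes_{\cO_k} k_\p/\cO_{k,\p} = 0$. So the image of \eqref{kummer} lies
in $S(N')$.

The kernel of $S(N') \to S(N)$ lies in $H^1(N/N',W^{G_N})$, which is killed by $p$
by Lemma \ref{tors}. Thus $p\xi$ kills the left side of \eqref{kummer}. Since
$A(N')$ is finitely generated, it follows that $\xi$ kills the $\Q_p$-vector space
$$
Y := A(N') \otimes_{\cO_k} k_\p.
$$
Every character $\psi$ of $\Gamma$ occurring in $Y \otimes \bar\Q_p$ therefore has
$\psi(\xi) = 0$, and so $\psi(\theta_0) = 0$. The action of $\Gamma$ on $Y$ factors
through a finite group, so $\theta_0 Y = 0$.

Now $A(N') \otimes \Q$ embeds in $Y$, so $\theta_0 A(N')$ is torsion. As $N'$ was
arbitrary, Lemma \ref{tors} shows that $p\theta_0$ kills $A(N)$.
\end{proof}

\begin{lem}
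\label{one}
Let $K/F$ be a $\Z_p^d$-extension, and let $C_0$ be a smooth, projective, connected
curve over $F$ with $C_0(F)$ nonempty and $C_0(K)$ finite. Then some smooth,
projective, geometrically connected curve $C$ over $F$ has $|C(K)| = 1$.
\end{lem}

\begin{proof}
Let $P_0,\ldots,P_m$ be the closed points of $C_0$ underlying $C_0(K)$, with
$P_0 \in C_0(F)$. Let $F_i \subset K$ be the residue field of $P_i$, and let $\cO$
be the semilocal ring of $C_0$ at these points. Let $g_0 \in F[y]$ be $y$ times a
monic irreducible polynomial of degree $14$. For $i > 0$ let $g_i \in F_i[y]$ be
monic and irreducible of degree $15$. Choose a monic $g \in \cO[y]$ of degree $15$
that reduces to $g_i$ at $P_i$ for every $i$.

The algebra $\cO[y]/(g)$ is finite \'etale over $\cO$. Let $C$ be the smooth
projective model of the component that contains the point $(P_0,0)$. It has an
$F$-point, so it is geometrically connected. Every point of $C(K)$ lies above some
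$P_i$ and gives a root in $K$ of a conjugate of $g_i$. Elements of $K$ have
$p$-power degree over $F_i$, and neither $14$ nor $15$ is a prime power. So
$(P_0,0)$ is the only point of $C(K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be an intermediate field of $K/F$. Choose a finite extension $L$ of $F$
that satisfies \eqref{hyp} and contains the fixed field of a torsion-free open
subgroup of $\Gal(M/F)$. Then $ML/L$ is a $\Z_p^e$-extension with $e = r(M)$, and
Theorem \ref{relthm} shows that $M$ has a relation.

By Corollary \ref{zero} there is a curve, \'etale over $\bA^1$, that has an
$F$-point and all of whose $K$-points lie in the finite fiber above $0$. Let $C_0$
be the smooth projective model of a component that contains an $F$-point. Then
$C_0(K)$ is finite, and Lemma \ref{one} gives the curve $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
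Each of the listed fields is Galois over $F$, and its Galois group has an open
subgroup isomorphic to $\Z_p^d$ for some $d$. This follows from class field theory
for (i) and (ii), and from \cite[\S4]{ST} for (iii). Any finite extension of such a
field is a $\Z_p^d$-extension of a number field, so Theorem \ref{main} applies to
it.
\end{proof}

\section{Additional remarks}

\begin{rem}
When $e = 1$, the set $\Delta$ in the proof of Theorem \ref{relthm} can be taken to
have one element. Then $pA(N)$ is defined over a number field, so $A(N)$ has finite
rank. When $e \ge 2$ we do not know whether $A$ can be chosen to have finite rank
over $N$. The finiteness of $S(L)$ does not prevent $\xi$ from vanishing on a whole
coset $\{\psi : \psi(\tau) = \epsilon\}$ with $\epsilon \ne 1$. This is why Section
\ref{rel} is needed.
\end{rem}

\begin{rem}
Applied to the compositum of the $\Z_p$-extensions of $F$, Theorem \ref{main} gives
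one curve over $F$ that has a single point in all of these extensions at once. If
$F$ is not totally real, there are uncountably many of them.
\end{rem}

\begin{rem}
The proof needs the Galois group to be abelian, above all in Theorem \ref{monsky},
and it controls Selmer groups at one prime $p$ only. It does not decide whether
$F(B[p^\infty])$ can be large for an elliptic curve $B$ without complex
multiplication. Nor does it cover, for a general number field $F$, the compositum
of a $\Z_p$-extension and a $\Z_q$-extension with $p \ne q$.
\end{rem}

\end{document}
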